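\documentclass[12pt,letterpaper]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumerate,csquotes}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\dH}{d_{\mathsf H}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{\textsc{The cost of privacy in robust density estimation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
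\maketitle

\begin{abstract}
We show that robustness implies differential privacy for every class of densities, with a nearly linear bound on the sample size. Suppose that a class can be estimated in total variation from $n$ observations, with an error that grows at a bounded linear rate in the fraction of observations that are replaced. Then it can be estimated under $(\varepsilon,\delta)$-differential privacy, with the same accuracy and robustness up to constants, from $O(n\varepsilon^{-1}\log(1/\delta)\log\log(n/\delta))$ observations. No dimension, volume or covering number enters this bound, and it is optimal up to the doubly logarithmic factor. A parallel result holds for the Hellinger loss. The proof turns the threshold breakdown point into an objective function, whose minimizer is as accurate as the original estimator and has squared Hellinger sensitivity $O(1/n)$ at every dataset. As applications we obtain private estimators for all classes whose Yatracos sets have finite VC dimension, and for mixtures of exponential families with unrestricted parameters.
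\end{abstract}

\section{Introduction}

Differential privacy is the standard way of limiting what a statistical procedure reveals about one observation \citep{dmns06}, and robust estimators have long served as its raw material \citep{dl09}. For finite dimensional parameters there is a general conversion of robust estimators into private ones, whose cost depends on the dimension through a ratio of volumes \citep{auz23,hkmn23}. It does not apply directly to density estimation, as \citet{amn24} point out. A class of densities need not carry a volume, and already for Gaussian mixtures a small total variation ball contains infinitely many well separated densities. Sharp bounds for such classes have therefore been sought one class at a time. This leaves the following question open.
\begin{displayquote}
\emph{If a class of densities can be estimated robustly from $n$ observations, can it be estimated privately from about $n$ observations?}
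\end{displayquote}
We prove that it can. Our starting point is the threshold breakdown point of \citet{ka26}, which counts the replacements needed to move a statistic by a given amount, together with its inverse, the $m$-sensitivity. Those authors use these curves to diagnose a given estimator. We optimize over the point from which the curves are measured, and so construct a new estimator. There are three contributions.
\begin{enumerate}[(a)]
\item \emph{The breakdown center:} a robust estimator has a sensitivity curve of order $\alpha+m/n$ at typical samples, where $\alpha$ is its statistical error. We modify it so that its squared Hellinger sensitivity is $O(m/n)$, with no intercept, at all samples. The error grows by a factor of at most four.
\item \emph{From robustness to privacy:} a smoothed pointwise median of such estimators can be sampled many times under differential privacy. Running the robust estimator on the synthetic sample gives a private estimator, with a sample size that is larger by a factor $O(\varepsilon^{-1}\log(1/\delta)\log\log(n/\delta))$.
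\item \emph{Optimality:} a factor $\varepsilon^{-1}\log(1/\delta)$ is necessary. So is the loss of accuracy in our theorem, which is proportional to the slope of the sensitivity curve. In particular, the robustness assumption cannot simply be dropped.
\end{enumerate}

\subsection{Related Literature}

Sample-efficient private density estimators have relied on a bound on the size of the class. \citet{bksw19} and \citet{aak21} use finite or locally small covers, and \citet{aal24,aal25} use list decoding. For structured distributions on an ordered finite domain, the bounds of \citet{dhs15} grow with the domain size. \citet{bkms24} found a class that can be learned to a fixed accuracy but cannot be learned privately to the same accuracy. The closest result to ours is that of \citet{abk26}, who recently proved that classes that are learnable to every accuracy are also privately learnable. Our concern is the number of observations. We know of no earlier general bound that is nearly linear in the non-private sample size, even when the Yatracos sets of the class have finite VC dimension.

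The threshold breakdown point is closely related to the score of the inverse sensitivity mechanism \citep{ad20,auz23,hkmn23}, as \citet{ka26} note. That mechanism samples from an exponential tilt of a reference measure, which is where the volume enters. We minimize a strongly convex function instead. This step is in the spirit of Kirszbraun's extension theorem and its H\"older version \citep{minty70}. Strongly convex programs were used to stabilize statistics for private release by \citet{rs16} and \citet{kmv22}.

Our sampler is a form of subsample-and-aggregate \citep{nrs07}. Its soft threshold resembles those used in private partition selection \citep{dvgm22}, and its analysis uses the moment method of R\'enyi differential privacy \citep{mironov17}. Private sampling was introduced by \citet{rsss21}; see \citet{ikm25} and \citet{zye26} for Gaussian models.

\subsection{Organization of the Paper}

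Section~\ref{sec:def} defines the threshold breakdown point of a density estimator. Section~\ref{sec:center} constructs the breakdown center, and Section~\ref{sec:sampling} builds the private sampler. Section~\ref{sec:main} contains the main theorem and its applications. Section~\ref{sec:lower} gives the lower bounds, and Section~\ref{sec:conclusion} lists what remains open. The proofs are collected in the Appendix.

\section{Threshold Breakdown of Density Estimators}
\label{sec:def}

Let $\cX$ be a standard Borel space with a $\sigma$-finite measure $\mu$. Densities are probability densities with respect to $\mu$, and integrals over $\cX$ are taken against $\mu$. For nonnegative integrable $p$ and $q$, put
\[
\TV(p,q)=\frac12\int|p-q|,\qquad h^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2 .
\]
Then $h^2\le\TV$, and both are at most one for densities. The loss $\rho$ stands for either $\TV$ or $h^2$. An estimator is a Borel map $T$ from $\cX^n$ to the densities. We write $\dH(x,y)=\#\{i:x_i\ne y_i\}$, and $C$ denotes an absolute constant that may change between occurrences.

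The first definition is that of \citet{ka26}, with $\rho$ in place of the absolute difference.

\begin{definition}
The threshold breakdown point and the $m$-sensitivity of $T$ at $x\in\cX^n$ are
\begin{align*}
\BP_\eta(T,x)&=\frac1n\min\{\dH(x,y):y\in\cX^n,\ \rho(T(y),T(x))\ge\eta\},\\
\eta_{m/n}(T,x)&=\sup\{\rho(T(y),T(x)):y\in\cX^n,\ \dH(x,y)\le m\},
\end{align*}
where $\min\varnothing=\infty$.
\end{definition}

\begin{definition}
A sample $x\in\cX^n$ is \emph{$(\alpha,\kappa)$-regular for a density $p$} if
\begin{equation}\label{eq:regular}
\rho(T(y),p)\le\alpha+\kappa\,\frac{\dH(x,y)}n\qquad\text{for all }y\in\cX^n .
\end{equation}
\end{definition}

This is the usual form of a guarantee under adversarial replacement. For $\rho=\TV$, the triangle inequality shows that it is equivalent, up to a constant factor in $\alpha$, to the two conditions $\rho(T(x),p)\le\alpha$ and $\eta_{m/n}(T,x)\le\alpha+\kappa m/n$ for all $m$. The second of these says that $\BP_\eta(T,x)\ge(\eta-\alpha)/\kappa$ for all $\eta$.

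\begin{definition}
A randomized procedure $A$ on $\cX^N$ is \emph{$(\varepsilon,\delta)$-private} if $\PP(A(y)\in E)\le e^\varepsilon\PP(A(y')\in E)+\delta$ for all events $E$ and all $y,y'$ with $\dH(y,y')\le1$.
\end{definition}

We take $0<\varepsilon\le1$ and $0<\delta<1$ throughout.

\section{The Breakdown Center}
\label{sec:center}

Regularity falls short of what privacy needs in two ways. It holds only at typical samples, and it lets one replacement move the estimate by order $\alpha$, which is usually far larger than $1/n$. To remove both defects we first embed the loss in a Hilbert space $\HH$.

For $\rho=h^2$, let $\HH=L^2(\mu)$, $\Psi(p)=\sqrt p$ and $\Gamma(v)=v^2$. For $\rho=\TV$, let $\HH=L^2(\cX\times(0,\infty),\mu\otimes\mathrm dt)$ and use the classical subgraph embedding,
\[
\Psi(p)(z,t)=\II\{t<p(z)\},\qquad \Gamma(v)(z)=\int_0^\infty\min\{4v(z,t)^2,1\}\dd t .
\]
In both cases $\Gamma$ maps an arbitrary vector of $\HH$ back to a nonnegative function on $\cX$.

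\begin{lemma}\label{lem:embed}
For all densities $p,q$ and all $v,v'\in\HH$,
\begin{gather*}
\|\Psi(p)\|=1,\qquad \tfrac12\|\Psi(p)-\Psi(q)\|^2=\rho(p,q),\qquad \textstyle\int\Gamma(v)\le4\|v\|^2,\\
\rho(\Gamma(v),p)\le2\|v-\Psi(p)\|^2,\qquad h^2(\Gamma(v),\Gamma(v'))\le2\|v-v'\|^2 .
\end{gather*}
\end{lemma}

The threshold breakdown point can now be measured from any $v\in\HH$:
\[
\BP_\eta(T,x;v)=\frac1n\min\bigl\{\dH(x,y):\tfrac12\|\Psi(T(y))-v\|^2\ge\eta\bigr\}.
\]
The choice $v=\Psi(T(x))$ gives $\BP_\eta(T,x)$. For a slope $\kappa>0$, put
\begin{equation}\label{eq:F}
F_x(v)=\sup_{\eta\ge0}\bigl\{\eta-\kappa\,\BP_\eta(T,x;v)\bigr\}
=\sup_{y\in\cX^n}\Bigl\{\tfrac12\|\Psi(T(y))-v\|^2-\kappa\,\frac{\dH(x,y)}n\Bigr\}.
\end{equation}
This is the smallest intercept of a line of slope $\kappa$ that lies above the $m$-sensitivity curve measured from $v$.

\begin{definition}
The \emph{breakdown center} $v_x$ is the minimizer of $F_x$ over the closed unit ball of $\HH$. The \emph{centered estimator} is $T^\circ(x)=\Gamma(v_x)$.
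\end{definition}

\begin{theorem}\label{thm:center}
For every $T$ and $\kappa>0$, the breakdown center exists and is unique, and $\int T^\circ(x)\le4$. Moreover:
\begin{enumerate}[(i)]
\item For all $x,y\in\cX^n$, $\ h^2(T^\circ(x),T^\circ(y))\le4\kappa\,\dH(x,y)/n$.
\item If $x$ is $(\alpha,\kappa)$-regular for $p$, then $\rho(T^\circ(y),p)\le4\{\alpha+\kappa\,\dH(x,y)/n\}$ for all $y\in\cX^n$.
\end{enumerate}
\end{theorem}

Part (i) assumes nothing about the estimator or the data. Robustness is used only in part (ii), to show that centering preserves accuracy.

\section{Private Sampling}
\label{sec:sampling}

Two densities at squared Hellinger distance of order $1/n$ cannot be told apart from much fewer than $n$ draws. This suggests releasing a synthetic sample from $T^\circ$. Such a sample is not yet private, because one observation can still create mass on a set that had none. We deal with this by aggregating over blocks.

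Fix the desired number $s\ge1$ of synthetic observations, and put
\begin{equation}\label{eq:phi}
c=10\log\log\frac{2000s}\delta,\qquad J(u)=e^{c(3/5-u)_+},\qquad \phi(u)=e^{1-J(u)}\,\II\{u\ge2/5\}.
\end{equation}
The function $\phi$ is nondecreasing, vanishes below $2/5$, and equals one from $3/5$ on. Given $y\in\cX^{kn}$, the sampler proceeds as follows.
\begin{enumerate}[1.]
\item Split $y$ into $k$ consecutive blocks of size $n$, and let $q_j$ be the value of $T^\circ$ on block $j$.
\item For $z\in\cX$ and $t>0$, compute
\begin{equation}\label{eq:median}
u(z,t)=\frac1k\#\{j:q_j(z)>t\},\qquad \bar q(z)=\int_0^\infty\phi(u(z,t))\dd t .
\end{equation}
\item Draw a Poisson process on $\cX$ with intensity $8s\bar q\dd\mu$. Report failure if it has fewer than $s$ points. Otherwise put the points in random order and return the first $s$.
\end{enumerate}
The value $\bar q(z)$ is a weighted average of the middle fifth of $q_1(z),\dots,q_k(z)$, so it is a smoothed median.

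\begin{theorem}\label{thm:sampler}
Let $T$ be any estimator, let $\kappa>0$ and $\ell=\log(2/\delta)$, and assume that
\begin{equation}\label{eq:k}
k\ge\frac c\varepsilon\max\Bigl\{8\ell,\ 160\sqrt{\kappa s\ell/n}\Bigr\}.
\end{equation}
\begin{enumerate}[(i)]
\item The sampler is $(\varepsilon,\delta)$-private.
\item Suppose that at least $7k/10$ blocks of $x\in\cX^{kn}$ are $(\alpha,\kappa)$-regular for a density $p$. Let $y\in\cX^{kn}$ satisfy
\[
\tau:=80\Bigl\{\alpha+\kappa\,\frac{\dH(x,y)}{kn}\Bigr\}\le\frac14 .
\]
On input $y$ the sampler fails with probability at most $e^{-s/4}$. Given that it does not fail, it returns $s$ independent draws from a density $\tilde p$ with $\rho(\tilde p,p)\le\tau$.
\end{enumerate}
\end{theorem}

\section{Private Density Estimation}
\label{sec:main}

\subsection{Assumptions}

Let $\cF$ be an arbitrary class of densities and let $T$ be an estimator on $\cX^n$. We consider two conditions, with $\alpha>0$ and $\kappa,\kappa'\ge1$.
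\begin{enumerate}
\item[(A1)] For every $p\in\cF$, an i.i.d.\ sample of size $n$ from $p$ is $(\alpha,\kappa)$-regular for $p$ with probability at least $9/10$.
\item[(A2)] For every $p\in\cF$ and every density $q$, an i.i.d.\ sample $X$ of size $n$ from $q$ satisfies $\rho(T(X),p)\le\alpha+\kappa'\rho(q,p)$ with probability at least $4/5$.
\end{enumerate}
Condition (A1) is robustness to replacement, and (A2) is robustness to misspecification. For $\rho=\TV$, (A1) implies (A2) with $\kappa'=10\kappa$. Indeed, samples from $p$ and $q$ can be coupled to differ in $n\TV(p,q)$ positions on average. By Markov's inequality they differ in more than $10n\TV(p,q)$ positions with probability at most $1/10$.

\subsection{The Main Result}

Fix $\beta\in(0,1)$ and write
\[
\Lambda_n=\frac1\varepsilon\,\log\frac2{\beta\delta}\ \log\log\frac{16n}{\beta\delta}.
\]

\begin{theorem}\label{thm:main}
Assume (A1) and (A2), and let $N\ge C\sqrt\kappa\,n\Lambda_n$. There is an $(\varepsilon,\delta)$-private estimator $\widehat p$ on $\cX^N$ with the following property. Let $X$ be an i.i.d.\ sample of size $N$ from any $p\in\cF$, and let $Y\in\cX^N$ be any contaminated version of $X$, chosen independently of the internal randomness of $\widehat p$. Then, with probability at least $1-\beta$,
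\[
\rho(\widehat p(Y),p)\le C\kappa'\Bigl\{\alpha+\kappa\,\frac{\dH(X,Y)}N\Bigr\}.
\]
For $\rho=\TV$, (A1) alone suffices, and the bound holds with $\kappa$ in place of $\kappa'$.
\end{theorem}

For bounded $\kappa$ and fixed $\beta$ this is the bound stated in the abstract. The private estimator is itself robust and does not need to know the contamination level. By coupling, the total variation bound also covers data drawn from a density outside $\cF$.

Any estimator has a sensitivity curve of slope at most $n$. The same construction therefore gives a weaker bound under (A2) alone.

\begin{corollary}\label{cor:agnostic}
Assume (A2), and let $N\ge Cn^{3/2}\Lambda_n$. There is an $(\varepsilon,\delta)$-private estimator $\widehat p$ such that, for every $p\in\cF$ and every density $q$, an i.i.d.\ sample $X$ of size $N$ from $q$ gives $\rho(\widehat p(X),p)\le C\kappa'\{\alpha+\kappa'\rho(q,p)\}$ with probability at least $1-\beta$.
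\end{corollary}

\subsection{Yatracos Classes and Mixtures}

Minimum distance estimators \citep{yatracos85,dl01,ms08} satisfy (A1) at the usual sample sizes. Recall that the pseudo-dimension of a class of functions is the VC dimension of their subgraphs.

\begin{proposition}\label{prop:examples}
Let $\rho=\TV$, $0<\alpha<1$ and $V\ge1$. In each of the following cases, some estimator satisfies (A1) with $\kappa=2$.
\begin{enumerate}[(i)]
\item There is a class $\mathcal A$ of measurable sets with VC dimension at most $V$ such that $\TV(p,q)\le\sup_{A\in\mathcal A}|\int_A(p-q)|+\alpha/10$ for all $p,q\in\cF$, and $n=\lceil CV/\alpha^2\rceil$.
\item $\cF$ consists of the mixtures of at most $M$ densities from a class $\mathcal G$, the cone $\{wg:w>0,\ g\in\mathcal G\}$ has pseudo-dimension at most $V$, and $n=\lceil CMV\log(2M/\alpha)/\alpha^2\rceil$.
\end{enumerate}
\end{proposition}

Combining this with Theorem~\ref{thm:main} gives the following.

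\begin{corollary}\label{cor:examples}
In either case of Proposition~\ref{prop:examples}, $N\ge Cn\Lambda_n$ observations, of which $m$ may be replaced arbitrarily, suffice for $(\varepsilon,\delta)$-private estimation to total variation error $C(\alpha+m/N)$ with probability $1-\beta$.
\end{corollary}

Case (i) holds whenever the Yatracos sets $\{p>q\}$, $p,q\in\cF$, have VC dimension $V$. For densities on $\RR$ with $t$ polynomial pieces of degree at most $b$, one has $V=O(t(b+1))$, with no condition on the position or spacing of the knots. Case (ii) holds with $V=D+1$ for any $D$-parameter exponential family, with no bound on the parameters.

\begin{remark}
For mixtures of $M$ Gaussians in $\RR^d$ the resulting dependence on $(M,d)$ is $Md^2$ up to logarithms, compared with $Md^2+M^{1.5}d^{1.75}+M^2d$ in \citet{amn24}. Their bound has a better joint dependence on $\alpha$ and $\varepsilon$. Theorem~\ref{thm:main} is optimal as a statement about all classes, and particular classes can admit better rates.
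\end{remark}

\section{Lower Bounds}
\label{sec:lower}

In this section $\rho=\TV$. The first result concerns the sample size.

\begin{theorem}\label{thm:size}
Let $K\ge1$, $0<\alpha\le1/(2K)$ and $n\ge40/\alpha$. There is a class on a countable space that satisfies (A1) with these $n,\alpha$ and $\kappa=4$, and has the following property. Every $(\varepsilon,\delta)$-private estimator that has error at most $K\alpha$ with probability at least $1/2$, for each member of the class, needs
\[
N\ge\frac n{1920K\varepsilon}\log\frac\varepsilon{12\delta}
\]
uncontaminated observations.
\end{theorem}

For bounded $\kappa$, fixed $\beta$ and $\delta\le\min\{1/n,\varepsilon^2/144\}$, Theorems~\ref{thm:main} and~\ref{thm:size} differ by a factor $O(\log\log(1/\delta))$.

The second result concerns accuracy. On clean data Theorem~\ref{thm:main} turns an error $\alpha$ into an error of order $\kappa\alpha$. This cannot be avoided with a sample size that is polylogarithmic in $1/\delta$.

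\begin{theorem}\label{thm:slope}
Let $0<\alpha\le1$, $1\le\kappa\le1/\alpha$ and $n=\lceil160/\alpha\rceil$. For every $\delta$ there is a class that satisfies (A1) with these $n,\alpha,\kappa$, and has the following property. Every $(1,\delta)$-private estimator that has error at most $\kappa\alpha/32$ with probability at least $2/3$, for each member of the class, needs $N\ge\alpha^{3/2}/(C\delta)$ uncontaminated observations.
\end{theorem}

The class hides its parameter in a light but very informative component, an idea due to \citet{bkms24}. The proof is a fingerprinting argument \citep{buv14,klsu19}. With $\kappa=1/\alpha$, it shows that the ordinary sample complexity at a fixed accuracy does not control the private sample complexity, even at accuracy $1/32$.

\section{Concluding Remarks}
\label{sec:conclusion}

Minimizing over the point from which the threshold breakdown curve is measured turns robustness at typical samples into stability at all samples. For density estimation this determines the worst-case cost of privacy up to a doubly logarithmic factor. We do not know whether that factor can be removed, nor whether the exponent $3/2$ in Corollary~\ref{cor:agnostic} is needed when only misspecification is tolerated. Our results concern dominated classes and sample size. The supremum in \eqref{eq:F} ranges over all datasets, and we make no claim of computational efficiency.

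{\small

}

\appendix

\section{Proofs of Main Results}

\subsection{Proof for the Breakdown Center: Lemma~\ref{lem:embed} and Theorem~\ref{thm:center}}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
For $\rho=h^2$, the claims follow from $\sqrt{\Gamma(v)}=|v|$ and $\bigl||v|-|v'|\bigr|\le|v-v'|$.

Let $\rho=\TV$. The two identities follow from $\int_0^\infty(\II\{t<a\}-\II\{t<b\})^2\dd t=|a-b|$ for $a,b\ge0$. The bound on $\int\Gamma(v)$ is immediate. Put $\chi(a)=\min\{2|a|,1\}$. Then
\[
|\chi(a)^2-b|\le4(a-b)^2\qquad\text{for }a\in\RR,\ b\in\{0,1\}.
\]
This is clear for $b=0$. For $b=1$, the left side is at most one and vanishes unless $|a|<1/2$, in which case the right side exceeds one. Since $p(z)=\int_0^\infty\Psi(p)(z,t)\dd t$, integration gives $\int|\Gamma(v)-p|\le4\|v-\Psi(p)\|^2$.

Finally, $\sqrt{\Gamma(v)(z)}$ is the $L^2(\mathrm dt)$ norm of $\chi(v(z,\cdot))$, and $\chi$ is $2$-Lipschitz. The triangle inequality gives
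\[
\Bigl(\sqrt{\Gamma(v)(z)}-\sqrt{\Gamma(v')(z)}\Bigr)^2\le4\int_0^\infty(v(z,t)-v'(z,t))^2\dd t .
\]
Integrating over $z$ proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
\emph{Step 1: Strong convexity.} By \eqref{eq:F}, $F_x(v)-\frac12\|v\|^2$ is a finite-valued supremum of $1$-Lipschitz affine functions. Hence $F_x$ is continuous, and for $t\in[0,1]$,
\begin{equation}\label{eq:convex}
F_x((1-t)v+tv')\le(1-t)F_x(v)+tF_x(v')-\frac{t(1-t)}2\|v-v'\|^2 .
\end{equation}
Taking $y=x$ in \eqref{eq:F} shows that $F_x\ge0$. By \eqref{eq:convex} with $t=1/2$, every minimizing sequence in the unit ball is Cauchy. So the minimizer $v_x$ exists and is unique, and $\int T^\circ(x)\le4$ by Lemma~\ref{lem:embed}. Now take $v=v_x$ in \eqref{eq:convex}, bound the left side below by $F_x(v_x)$, and let $t\downarrow0$. This gives
\begin{equation}\label{eq:growth}
\tfrac12\|v'-v_x\|^2\le F_x(v')-F_x(v_x)\qquad\text{whenever }\|v'\|\le1 .
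\end{equation}

\emph{Step 2: Stability.} The triangle inequality for $\dH$ gives
\begin{equation}\label{eq:lip}
|F_x(v)-F_y(v)|\le\kappa\,\dH(x,y)/n\qquad\text{for all }v .
\end{equation}
Apply \eqref{eq:growth} at $x$ with $v'=v_y$ and at $y$ with $v'=v_x$, and add:
\[
\|v_x-v_y\|^2\le\{F_x(v_y)-F_y(v_y)\}+\{F_y(v_x)-F_x(v_x)\}\le2\kappa\,\dH(x,y)/n .
\]
Part (i) follows from Lemma~\ref{lem:embed}.

\emph{Step 3: Accuracy.} By Lemma~\ref{lem:embed}, condition \eqref{eq:regular} says exactly that $F_x(\Psi(p))\le\alpha$. Using \eqref{eq:growth}, $F_y\ge0$ and \eqref{eq:lip},
\[
\tfrac12\|\Psi(p)-v_y\|^2\le F_y(\Psi(p))\le\alpha+\kappa\,\dH(x,y)/n .
\]
Part (ii) again follows from Lemma~\ref{lem:embed}.
\end{proof}

\begin{remark}
For fixed $v$, the set $\{x:F_x(v)>t\}$ is a projection of a Borel set and hence universally measurable. The space $\HH$ is separable, and by \eqref{eq:growth}, $v_x$ is a limit of approximate minimizers chosen from a fixed countable dense subset of the ball. Thus $T^\circ$ and the set of regular samples are universally measurable, and all probabilities below are well defined.
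\end{remark}

\subsection{Proof for Private Sampling: Theorem~\ref{thm:sampler}}

We first bound the effect of one block on the smoothed median at one point.

\begin{lemma}\label{lem:point}
Let $u^-,u^+:(0,\infty)\to[0,1]$ be nonincreasing and eventually zero, with $u^+=u^-+k^{-1}\II_{[a,b)}$ for some $0\le a\le b$. Put
\[
f^\pm=\phi(u^\pm)\,\II\{u^-\ge2/5\},\qquad g^\pm=\int_0^\infty f^\pm\dd t,\qquad\gamma=e^{c/k}-1 .
\]
Then $g^-$ and $g^+$ are both zero or both positive. In the second case $w=\log(g^+/g^-)$ is nonnegative, and
\[
g^+w^2e^{rw}\le24\gamma^2(\sqrt b-\sqrt a)^2\qquad\text{for }0\le r\le1/(2\gamma).
\]
\end{lemma}

\begin{proof}
The functions $f^-\le f^+$ have the same support, which gives the first two claims. Suppose that $g^+>0$. Let $W=J(u^+)\II_{[a,b)}$, and let $\overline W$ be the mean of $W$ under the probability density $f^+/g^+$. Since $J(u^-)\le e^{c/k}J(u^+)$, we have $f^-\ge f^+e^{-\gamma W}$. By Jensen's inequality, $w\le\gamma\overline W$. With $G(\zeta)=\zeta e^{\zeta/4}$ and $r\gamma\le1/2$, it follows that
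\[
w^2e^{rw}\le\gamma^2G(\overline W)^2 .
\]
The function $f^+$ is nonincreasing, so $tf^+(t)\le g^+$, and hence $f^+(t)\le\sqrt{f^+(t)}\sqrt{g^+/t}$. Also,
\[
G(J(u^+))\sqrt{f^+}\le\sup_{\zeta\ge0}\zeta e^{1/2-\zeta/4}=4e^{-1/2}.
\]
Since $G$ is convex on $[0,\infty)$ and $G(0)=0$, a second use of Jensen's inequality gives
\[
G(\overline W)\le\frac1{g^+}\int_a^bG(J(u^+))f^+\dd t\le\frac{4e^{-1/2}}{\sqrt{g^+}}\int_a^b\frac{\dd t}{\sqrt t}=\frac{8e^{-1/2}(\sqrt b-\sqrt a)}{\sqrt{g^+}} .
\]
The result follows because $64/e<24$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}(i)]
Write $\PP_g$ for the law of a Poisson process with intensity $8sg\dd\mu$. Let $y$ and $y'$ differ in one observation, which lies in block $j$, and mark the quantities computed from $y'$ with a prime. It suffices to show that $\PP_{\bar q}(E)\le e^\varepsilon\PP_{\bar q'}(E)+\delta$ for every event $E$. We have $|u-u'|\le1/k$, and Theorem~\ref{thm:center}(i) gives
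\begin{equation}\label{eq:block}
\int\Bigl(\sqrt{q_j}-\sqrt{q_j'}\Bigr)^2\le8\kappa/n .
\end{equation}
By \eqref{eq:phi} and \eqref{eq:k}, $k\ge c\ge10$.

\emph{Step 1: Removing the boundary.} Define
\[
g(z)=\int_0^\infty\phi(u)\,\II\{\min(u,u')\ge2/5\}\dd t ,
\]
and define $g'$ in the same way with $\phi(u')$ in place of $\phi(u)$. Where $u\ge2/5>u'$ we have $u<1/2$. There, $J(u)\ge e^{c/10}=\log(2000s/\delta)$, and so $\phi(u)\le e\delta/(2000s)$. Moreover, $\iint u=k^{-1}\sum_i\int q_i\le4$, so the set $\{u\ge2/5\}$ has $\mu\otimes\mathrm dt$ measure at most $10$. Therefore
\[
8s\int(\bar q-g)\le\frac{80e\delta}{2000}\le\frac\delta8 .
\]
A process with law $\PP_{\bar q}$ is the superposition of independent processes with laws $\PP_g$ and $\PP_{\bar q-g}$. The second is empty except with probability at most $\delta/8$. The same argument applies to $y'$, so
\begin{equation}\label{eq:edge}
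|\PP_{\bar q}(E)-\PP_g(E)|\le\delta/8,\qquad|\PP_{\bar q'}(E)-\PP_{g'}(E)|\le\delta/8 .
\end{equation}

\emph{Step 2: Moments of the privacy loss.} At each $z$, Lemma~\ref{lem:point} applies with $\{a,b\}=\{q_j(z),q_j'(z)\}$ and $\{g^-,g^+\}=\{g(z),g'(z)\}$. In particular $g$ and $g'$ have the same zero set. Put $w=\log(g/g')$ off this set and $w=0$ on it. Conditioning on the number of points of the process $\Pi$ gives the standard formulas
\[
L:=\log\frac{\mathrm d\PP_g}{\mathrm d\PP_{g'}}(\Pi)=\sum_{z\in\Pi}w(z)-8s\int(g-g'),
\]
\[
\log\EE_ge^{rL}=8s\int g\,\bigl\{e^{rw}-1+r(e^{-w}-1)\bigr\}.
\]
Take $r=2\ell/\varepsilon\ge1$. Since $e^\zeta-1-\zeta\le\frac12\zeta^2e^{|\zeta|}$, the expression in braces equals
\[
(e^{rw}-1-rw)+r(e^{-w}-1+w)\le r^2w^2e^{r|w|}.
\]
As $c\le k$, we have $\gamma\le2c/k$, and the first bound in \eqref{eq:k} gives $r\gamma\le1/2$. Lemma~\ref{lem:point}, \eqref{eq:block} and the second bound in \eqref{eq:k} now yield
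\[
\log\EE_ge^{rL}\le8s\cdot24r^2\gamma^2\cdot\frac{8\kappa}n\le24576\,\frac{\ell^2c^2\kappa s}{\varepsilon^2k^2n}\le\ell .
\]

\emph{Step 3: Conclusion.} By Markov's inequality, $\PP_g(L>\varepsilon)\le e^{\ell-r\varepsilon}=\delta/2$. Hence $\PP_g(E)\le e^\varepsilon\PP_{g'}(E)+\delta/2$. Together with \eqref{eq:edge},
\[
\PP_{\bar q}(E)\le e^\varepsilon\PP_{\bar q'}(E)+\Bigl(\frac12+\frac{1+e}8\Bigr)\delta\le e^\varepsilon\PP_{\bar q'}(E)+\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}(ii)]
Fix $z$ and order the values $q_j(z)$ as $q_{(1)}\ge\dots\ge q_{(k)}$. The integrand in \eqref{eq:median} lies in $[0,1]$. It equals one for $t<q_{(\lceil3k/5\rceil)}$ and zero for $t\ge q_{(\lceil2k/5\rceil)}$. Thus $\bar q(z)$ lies between these two order statistics. At least $2k/5$ of the values are therefore at least $\bar q(z)$, and at least $2k/5$ are at most $\bar q(z)$.

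Let $I$ index the regular blocks of $x$. At most $3k/10$ indices are outside $I$. So for at least $k/10$ indices $j\in I$, the value $\bar q(z)$ lies between $p(z)$ and $q_j(z)$. For these $j$, the integrand of $\rho(\bar q,p)$ at $z$ is at most that of $\rho(q_j,p)$. By Theorem~\ref{thm:center}(ii),
\[
\rho(\bar q,p)\le\frac{10}k\sum_{j\in I}\rho(q_j,p)\le40\Bigl\{\alpha+\kappa\,\frac{\dH(x,y)}{kn}\Bigr\}=\frac\tau2 .
\]
Let $Z=\int\bar q$. Then $(\sqrt Z-1)^2\le2h^2(\bar q,p)\le\tau\le1/4$, so $Z\ge1/4$. The number of points is Poisson with mean at least $2s$. By the Chernoff bound it is less than $s$ with probability at most $e^{-s/4}$. Given their number, the randomly ordered points are i.i.d.\ from $\tilde p=\bar q/Z$.

It remains to check that $\rho(\tilde p,p)\le2\rho(\bar q,p)$. For total variation this follows from $\TV(\tilde p,\bar q)=|Z-1|/2\le\TV(\bar q,p)$. For the Hellinger loss, put $A=\int\sqrt{\tilde pp}\in[0,1]$. Then
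\[
h^2(\tilde p,p)=1-A\le1-A^2=\min_{t\ge0}\int(t\sqrt{\tilde p}-\sqrt p)^2\le2h^2(\bar q,p).\qedhere
\]
\end{proof}

\subsection{Proof for Private Estimation: Theorem~\ref{thm:main} and Corollary~\ref{cor:agnostic}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R=\lceil6\log(3/\beta)\rceil$, $s=Rn$ and $k=\lfloor N/n\rfloor$. If $C$ is large enough, then \eqref{eq:k} holds and $k\ge50\log(3/\beta)$. Run the sampler on the first $kn$ observations. If it fails, return a fixed density. Otherwise split its output into $R$ blocks of size $n$ and apply $T$ to each, obtaining $T_1,\dots,T_R$. By Lemma~\ref{lem:embed}, $\sqrt\rho$ is a metric. Return a $T_i$ that minimizes the radius of the smallest $\sqrt\rho$-ball about $T_i$ containing more than half of $T_1,\dots,T_R$. This is a function of the output of the sampler, so it is $(\varepsilon,\delta)$-private.

For accuracy we use only (A2) and the following property, which follows from (A1) with $\bar\alpha=\alpha$.
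\begin{itemize}
\item[$(*)$] The blocks of $X$ are independent, and each is $(\bar\alpha,\kappa)$-regular for $p$ with probability at least $4/5$.
\end{itemize}
By Hoeffding's inequality, at least $7k/10$ blocks are regular, except with probability $e^{-k/50}\le\beta/3$. Condition on such an $X$ and on $Y$. Put $\tau=160\{\bar\alpha+\kappa\dH(X,Y)/N\}$ and $\zeta=\alpha+\kappa'\tau$. We show that $\rho(\widehat p(Y),p)\le9\zeta$ with conditional probability at least $1-2\beta/3$.

If $\tau>1/4$, then $9\zeta>1$ and there is nothing to prove. Otherwise Theorem~\ref{thm:sampler}(ii) applies, since $kn\ge N/2$. Except with probability $e^{-s/4}\le\beta/3$, the synthetic data are i.i.d.\ from a density $\tilde p$ with $\rho(\tilde p,p)\le\tau$. By (A2), each of the independent events $\rho(T_i,p)\le\zeta$ has probability at least $4/5$. By Hoeffding's inequality, more than half of them occur, except with probability $e^{-0.18R}\le\beta/3$. In that case the minimal radius is at most $2\sqrt\zeta$, and the selected ball contains some $T_i$ within distance $\sqrt\zeta$ of $p$. Its center is then within distance $3\sqrt\zeta$ of $p$, as claimed.
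\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:agnostic}]
Use the same estimator with $\kappa=n$, and put $\bar\alpha=\alpha+\kappa'\rho(q,p)$. Since $\rho\le1$ on densities, every $x$ with $\rho(T(x),p)\le\bar\alpha$ is $(\bar\alpha,n)$-regular for $p$. Hence (A2) implies $(*)$ for a sample from $q$, and the preceding proof applies with $Y=X$.
\end{proof}

\subsection{Proof for Yatracos Classes and Mixtures: Proposition~\ref{prop:examples}}

\begin{proof}
\emph{Step 1: A minimum distance estimator.} Enumerate a countable dense subset $\cF_0$ of $\cF$ in total variation. Suppose that for distinct $p,q\in\cF_0$ we have functions $t_{pq}:\cX\to[0,1]$ with
\begin{equation}\label{eq:tests}
t_{qp}=1-t_{pq},\qquad\int t_{pq}(p-q)\ge\TV(p,q)-\alpha/4 .
\end{equation}
Put $\Delta_p(x)=\sup_q|n^{-1}\sum_it_{pq}(x_i)-\int t_{pq}p|$. Let $T(y)$ be the first $q\in\cF_0$ with $\Delta_q(y)\le\inf_p\Delta_p(y)+\alpha/4$. For $p\in\cF_0$ and all $x,y$,
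\[
\TV(T(y),p)\le\Delta_p(y)+\Delta_{T(y)}(y)+\frac\alpha4\le2\Delta_p(x)+\frac{2\dH(x,y)}n+\frac\alpha2 .
\]
Suppose further that $\EE_p\Delta_p(X)\le\alpha/160$ for all $p\in\cF_0$. By Markov's inequality, $X$ is then $(3\alpha/4,2)$-regular for $p$ with probability at least $19/20$. Any $p\in\cF$ is within $\min\{\alpha/4,1/(20n)\}$ of a member of $\cF_0$, and the two sampling laws then differ by at most $1/20$. This gives (A1). It remains to construct the tests and bound $\EE_p\Delta_p$.

\emph{Step 2: Case (i).} For each unordered pair choose $A\in\mathcal A$ with $|\int_A(p-q)|\ge\TV(p,q)-\alpha/4$. Let $t_{pq}$ and $t_{qp}$ be the indicators of $A$ and its complement, in the order that gives \eqref{eq:tests}. The expected uniform deviation of empirical frequencies over a countable class of VC dimension at most $V$ is at most $C\sqrt{V/n}$ \citep[Chapters 3 and 4]{dl01}. This gives the required bound.

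\emph{Step 3: Case (ii).} We cover the components separately, as \citet{lecestre23} does for Hellinger tests. Put $\gamma=\alpha/4$, and let $t_{pq}$ be
\[
\frac12+\frac{p-q}{2\gamma(p+q)}
\]
truncated to $[0,1]$, with value $1/2$ where $p+q=0$. It differs from $\II\{p>q\}$ by at most $1/2$, and only where $|p-q|\le\gamma(p+q)$. Hence \eqref{eq:tests} holds.

Fix $p$. On $\{p>0\}$ we have $t_{pq}=G(q/p)$, where $G$ is $\gamma^{-1}$-Lipschitz and vanishes on $[2,\infty)$. Write $q=\sum_{i\le M}w_ig_i$ with all $w_i>0$, repeating components if necessary. Then
\[
t_{pq}=G\Bigl(2\sum_{i\le M}\min\{w_ig_i/(2p),1\}\Bigr).
\]
Division by a fixed positive function and truncation do not increase the pseudo-dimension. By \citet{haussler95}, a $[0,1]$-valued class of pseudo-dimension at most $V$ has a $\zeta$-cover in $L^1(Q)$ of size at most $e(V+1)(2e/\zeta)^V$, for every probability measure $Q$. Take $\zeta=\gamma\alpha/(2000M)$. Then $\{t_{pq}\}_q$ has an $(\alpha/1000)$-cover in empirical $L^1$ whose size $\mathcal N$ satisfies $\log\mathcal N\le CMV\log(2M/\alpha)$. Symmetrization and the maximal inequality for finitely many Rademacher sums give
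\[
\EE_p\Delta_p(X)\le\frac{2\alpha}{1000}+2\sqrt{\frac{2\log(2\mathcal N)}n}\le\frac\alpha{160}.\qedhere
\]
\end{proof}

\subsection{Proof of the Lower Bounds: Theorems~\ref{thm:size} and~\ref{thm:slope}}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Put $w=2K\alpha\le1$ and $M=\lfloor n\alpha/40\rfloor\ge n\alpha/80$. Let $\cX=\{0\}\cup(\{1,\dots,M\}\times\mathbb N)$. For $\theta\in\mathbb N^M$, let $p_\theta$ give mass $w/M$ to each point $(i,\theta_i)$ and mass $1-w$ to $0$.

\emph{Step 1: Robustness.} Let $T=p_{\hat\theta}$, where $\hat\theta_i$ is a most frequent second coordinate among the observations with first coordinate $i$. The clean count $n_i$ of $(i,\theta_i)$ is binomial with mean $\lambda=nw/M\ge80K$. Call $i$ light if $n_i<\lambda/2$. This has probability at most $4/\lambda$ by Chebyshev's inequality. So with probability at least $9/10$ there are at most $40M/\lambda$ light indices, and they contribute at most $40w/\lambda\le\alpha$ to the error.

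If $i$ is not light, then $\hat\theta_i\ne\theta_i$ requires at least $\lambda/2$ deletions and insertions with first coordinate $i$. With $m$ replacements this can happen for at most $4m/\lambda$ indices, which contribute at most $4m/n$. Thus (A1) holds with $\kappa=4$.

\emph{Step 2: Privacy.} Let $\widehat p$ be a private estimator as in the statement, and draw $\theta$ uniformly from $\{1,\dots,L\}^M$. The set $H=\{z:\widehat p(z)\ge w/(4M)\}$ has at most $4M/w$ elements. If $\TV(\widehat p,p_\theta)\le w/2$, then $H$ contains at least $M/3$ of the points $(i,\theta_i)$. Hence $\PP((i,\theta_i)\in H)\ge1/6$ for some $i$.

With probability at least $11/12$, the sample contains at most $g=12Nw/M$ copies of $(i,\theta_i)$. Replacing all copies by $0$ gives a sample that is independent of $\theta_i$. The set $H'$ computed from it therefore contains $(i,\theta_i)$ with probability at most $4M/(wL)$. Condition on $\theta$ and the sample, and apply the privacy inequality once for each replaced copy. Since $\sum_{0\le j<\lfloor g\rfloor}e^{j\varepsilon}\le e^{g\varepsilon}/\varepsilon$, averaging gives
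\[
\frac16-\frac1{12}\le e^{g\varepsilon}\Bigl(\frac{4M}{wL}+\frac\delta\varepsilon\Bigr).
\]
Letting $L\to\infty$ gives $g\varepsilon\ge\log\{\varepsilon/(12\delta)\}$. The claim follows from $M/w\ge n/(160K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Put
\[
D=\lceil\delta^{-2}\rceil,\quad B=\sqrt{20nD},\quad\sigma=3B/\alpha,\quad a=\alpha/2,\quad b=\kappa\alpha/8 .
\]
Let $\cX$ be the disjoint union of a point $\star$ and two copies of $\RR^D$. Under $p_\theta$, $\theta\in\RR^D$, an observation is of type 1 with law $\mathcal N(\theta,I)$ with probability $a$. It is of type 2 with law $\mathcal N(\theta,\sigma^2I)$ with probability $b$. Otherwise it equals $\star$. With $\Phi$ the standard normal distribution function, two type 2 laws are at total variation distance
\begin{equation}\label{eq:gauss}
2\Phi\Bigl(\frac{\|\theta-\theta'\|}{2\sigma}\Bigr)-1\le\frac{\|\theta-\theta'\|}{2\sigma}.
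\end{equation}

\emph{Step 1: Robustness.} Let $\hat\theta$ be the first type 1 observation that is within $2B$ of more than half of the type 1 observations, or $0$ if there is none. Let $T=p_{\hat\theta}$. By the inequalities of Chebyshev and Markov, with probability at least $9/10$ the clean sample has at least $an/2$ observations of type 1, all within $B$ of $\theta$.

After $m<an/4$ replacements the untouched ones still form a strict majority of type 1, so $\|\hat\theta-\theta\|\le3B$. The error is then at most $a+3bB/(2\sigma)\le\alpha$. If $m\ge an/4$, the error is at most $a+b\le\alpha+\kappa m/n$. This proves (A1).

\emph{Step 2: An accurate estimator correlates with $\theta$.} Let $\widehat p$ be a private estimator as in the statement. Let $\tilde\theta$ be the first point of $\mathbb Q^D$, in a fixed enumeration, with $\TV(\widehat p,p_{\tilde\theta})\le b/3$, or $0$ if there is none. If $\TV(\widehat p,p_\theta)\le b/4$, then such a point exists. In that case \eqref{eq:gauss} and $2\Phi(1)-1>7/12$ give $\|\tilde\theta-\theta\|\le2\sigma$.

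Put $U=\tilde\theta/\|\tilde\theta\|$, with $U=0$ if $\tilde\theta=0$. Then $\langle U,\theta\rangle\ge\|\theta\|-4\sigma$ with probability at least $2/3$, and $\langle U,\theta\rangle\ge-\|\theta\|$ always. Draw $\theta\sim\mathcal N(0,\omega^2I)$ with $\omega=100\sigma/\sqrt D$. Since $\EE\|\theta\|\ge\omega\sqrt{2D/\pi}\ge79\sigma$,
\[
\EE\langle U,\theta\rangle\ge\tfrac13\EE\|\theta\|-4\sigma\ge20\sigma .
\]
Let $\xi_i$ be $X_i-\theta$ for type 1, $(X_i-\theta)/\sigma^2$ for type 2, and $0$ for $\star$. The posterior of $\theta$ is Gaussian, and its score $\sum_i\xi_i-\theta/\omega^2$ has posterior mean zero. Since $U$ and $\theta$ are independent given the data,
\begin{equation}\label{eq:score}
\sum_{i=1}^N\EE\langle U,\xi_i\rangle=\frac{\EE\langle U,\theta\rangle}{\omega^2}\ge\frac{\sqrt D}{5\omega}.
\end{equation}

\emph{Step 3: Privacy.} Let $U'$ be computed after replacing $X_i$ by $\star$. Condition on $\theta$ and the data, and integrate the privacy inequality for the events $\{\langle U,\xi_i\rangle>t\}$ over $0\le t\le\|\xi_i\|$. Taking expectations,
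\[
\EE\langle U,\xi_i\rangle\le e\,\EE\langle U',\xi_i\rangle_++\delta\,\EE\|\xi_i\| .
\]
Given $\theta$, the vector $U'$ is independent of $\xi_i$. As $\sigma\ge1$, $\langle U',\xi_i\rangle$ is a mixture of centered normals with variance at most one, and $\EE\|\xi_i\|\le\sqrt D$. The right side is therefore at most $2+\delta\sqrt D\le3\delta\sqrt D$. Comparison with \eqref{eq:score} gives $N\ge1/(15\omega\delta)$. Finally, $\omega=300\sqrt{20n}/\alpha\le C\alpha^{-3/2}$.
\end{proof}

\end{document}
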